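\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\shP}{\mathscr{P}}
\newcommand{\shQ}{\mathscr{Q}}
\newcommand{\shS}{\mathscr{S}}
\newcommand{\shV}{\mathscr{V}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{{\rm alg}}
\newcommand{\red}{{\rm red}}
\newcommand{\mult}{\operatorname{mult}}
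\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Regular Calabi--Yau threefolds]
{Smoothness of regular Calabi--Yau threefolds of Picard number one over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a constant $p_0$ such that every regular projective threefold with $c_1=0$ and Picard number one is smooth over its field of constants, provided that the characteristic exceeds $p_0$. Nothing is assumed about the degree, the ground field, liftability or Frobenius splittings. The method also bounds the Hodge numbers of the smooth threefolds in this class, uniformly in all positive characteristics. In place of a polarization of bounded degree, which is not known to exist, we use Frobenius direct images of bounded slope.
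\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In characteristic zero, a fibration between smooth varieties is smooth over a dense open part of the base. In characteristic $p>0$ only the regularity of the generic fiber survives. This fiber lives over an imperfect field, and may acquire singularities or nilpotents after a field extension. For the fibrations arising in classification theory one expects this to happen only for small primes. For fibers with $c_1=0$ the question is the following: \emph{Given $n$, is every regular projective scheme $X$ of dimension $n$ with $h^0(\O_X)=1$ and numerically trivial dualizing sheaf smooth, once $p$ is large?}

For curves the answer is yes, with $p\geq 5$. The geometrically reduced case goes back to Tate \cite{Tate}. The general case is part of Schr\"oer's classification of regular genus-one curves \cite{Schroeer}, which treats them as the first instance of schemes with $c_1=0$ over function fields. For surfaces, Wang and Zhang \cite{WZ} proved geometric integrality when $p\geq 7$. In arbitrary dimension, Baudin \cite{Baudin} restricted the geometric singularities under quasi-$F$-splitting assumptions. The parallel theory for del Pezzo surfaces is in \cite{PW} and \cite{BT}.

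In dimension three a serious obstacle appears. Within a family of finite type over $\ZZ$ the question is easy: the locus of non-smoothness has bounded degree, and all its closed points have degree divisible by $p$. But Calabi--Yau threefolds are not known to form a bounded family, not even the complex ones of Picard number one. Our main result answers the question for Picard number one without proving boundedness.

\begin{maintheorem}
(see Thm.\ \ref{main smooth})
There is a constant $p_0$ with the following property. Let $X$ be a regular projective threefold over a field of characteristic $p>p_0$, with $h^0(\O_X)=1$, numerically trivial dualizing sheaf and Picard number one. Then $X$ is smooth.
\end{maintheorem}

The constant can be extracted from the proof, and is huge. A quintic hypersurface shows that $p_0\geq 41$. The second result holds for all primes.

\begin{maintheorem}
(see Thm.\ \ref{main hodge})
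The Hodge numbers of smooth projective threefolds in positive characteristic with $h^0(\O_X)=1$, numerically trivial dualizing sheaf and Picard number one are bounded by an absolute constant.
\end{maintheorem}

Over the complex numbers, Xu \cite{Xu} recently bounded the Hodge numbers of all Calabi--Yau threefolds. Our proof does not use his result, and applies whether or not $X$ lifts to characteristic zero.

In both theorems it suffices to assume that every non-zero effective divisor is ample. \emph{We do not know how to remove this assumption}, so the question remains open for general threefolds with $c_1=0$. The assumption is needed only to estimate Seshadri constants and to obtain smoothness in codimension one.

The proofs exploit that the condition $c_1=0$ singles out no scale. Shrink an ample divisor to a $\QQ$-divisor $L$ of bounded volume, let $\Phi$ be the absolute Frobenius, and put $q=p^e$. The vector bundle $\Phi^e_*\O_X(qL)$ has slope $L$, and its sections separate jets wherever the Seshadri constant of $L$ is not too small. It thus stands in for a very ample sheaf of bounded degree. By restricting such bundles to curves, we show that the Seshadri constants of $L$ are bounded below at all points of codimension at most one. This gives no control along certain curves. Nevertheless, a comparison of two degeneracy divisors bounds the cohomology of the bundles derived from the \emph{absolute} cotangent sheaf. If $X$ is not smooth, one of these bundles has a section that vanishes only at points of inseparable residue field. Its Koszul complex then produces cohomology of dimension at least $p/2$. In this last step we need the case of genus-one curves.

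Several ingredients have well-known sources. The link between Seshadri constants and Frobenius powers of maximal ideals is due to Musta\c{t}\u{a} and Schwede \cite{MS}. Transporting multiplicities along chains of curves is the method of Nadel \cite{Nadel} and Campana \cite{Campana}, developed for Seshadri constants in \cite{EKL} and \cite{HK}. There it rests on differentiation in characteristic zero, which we replace by a degree estimate. Bounding Chern numbers by nefness follows \cite{DPS}, and complexes that are exact away from a curve are used as in \cite{GLP}. Seshadri constants of auxiliary $\QQ$-divisors also play a key role in recent work on canonical non-vanishing, surveyed in \cite{Survey}.

\medskip
Here is the plan. Section \ref{Generalities} fixes conventions, and Section \ref{Statement} states the results. Section \ref{Frobenius} studies Frobenius direct images. Sections \ref{Generic} and \ref{Codimension} estimate Seshadri constants, first at the generic point and then along divisors. Section \ref{Cohomology} contains the cohomological bound, and Section \ref{Proofs} completes the proofs.

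\section{Generalities and conventions}
\label{Generalities}

Let $F$ be a field of characteristic $p>0$. In this paper a \emph{Calabi--Yau threefold} is a regular projective $F$-scheme $X$ of dimension three with $h^0(\O_X)=1$ and $\omega_X\equiv 0$. There is no condition on $h^1(\O_X)$ or $h^2(\O_X)$. By analogy with abelian varieties, we call $X$ \emph{simple} if every non-zero effective divisor is ample. This holds if the Picard number of $X$ is one. The generic point is denoted by $\eta$.

\begin{lemma}
\label{field change}
Let $X$ be a simple Calabi--Yau threefold.
\begin{enumerate}
\item It arises by base-change from a simple Calabi--Yau threefold over a finitely generated subfield.
\item Let $F\subset F'$ be finitely generated and separable, with $F$ algebraically closed in $F'$. Then $X\otimes F'$ is a simple Calabi--Yau threefold.
\end{enumerate}
\end{lemma}

\proof
Assertion (i) holds because regularity, numerical triviality and ampleness descend. In (ii) only simplicity needs an argument. Write $F'$ as the function field of a smooth and geometrically connected scheme $T$. After shrinking $T$, a non-zero effective divisor $S\subset X\otimes F'$ spreads out to a flat family over $T$. Let $t\in T$ be a closed point with separable residue field. The push-forward of $S_t$ to $X$ is ample, and its numerical class is $[\kappa(t):F]$ times that of $S$.
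\qed

\medskip
Smoothness and Hodge numbers are insensitive to field extensions. \emph{Except in Section \ref{Statement}, we therefore assume that $F$ is infinite and finitely generated}, of transcendence degree $d$ over $\FF_p$.

Our $X$ is then the generic fiber of a morphism between smooth $\FF_p$-schemes. Hence $\Omega_X=\Omega^1_{X/\FF_p}$ is locally free of rank $d+3$, with determinant $\omega_X$, and we have the exact sequence
$$
\Omega_F\otimes_F\O_X\longrightarrow\Omega_X\longrightarrow\Omega^1_{X/F}\longrightarrow 0.
$$
The \emph{corank} of a point $x\in X$ is the dimension of the kernel of $\Omega_F\otimes\kappa(x)\ra\Omega_X\otimes\kappa(x)$. It vanishes exactly at the smooth points.

\begin{lemma}
\label{corank}
If a closed point $x$ has corank at least $n$, then $p^n$ divides the inseparable degree of $\kappa=\kappa(x)$ over $F$.
\end{lemma}

\proof
The map $\Omega_F\otimes\kappa\ra\Omega_\kappa$ between $d$-dimensional vector spaces has a kernel of dimension at least $n$. So the same holds for its cokernel $\Omega^1_{\kappa/F}$, and $[\kappa:\kappa^pF]\geq p^n$.
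\qed

\medskip
We need the following known fact. For the extension $F\subset F^{1/p}$ it is \cite{JW}, Theorem 1.1. Further extensions add effective terms, by \cite{PW}, Theorem 1.1.

\begin{theorem}
\label{base change}
Let $Z$ be a normal projective scheme with $h^0(\O_Z)=1$, and let $Y$ be the normalization of $(Z\otimes F^\alg)_\red$. The pull-back of $K_Z$ is linearly equivalent to $K_Y+(p-1)M+\Delta$, where $\Delta$ is effective and $M$ belongs to a linear system without fixed components. If $Z$ is geometrically non-reduced, then $M\neq 0$.
\end{theorem}

Fix an algebraically closed extension $F\subset k$ of infinite transcendence degree. Given $x\in X$, choose $z\in X(k)$ lying over $x$. The \emph{Seshadri constant} of an ample $\QQ$-divisor $L$ is
$$
\eps(L,x)=\inf\frac{L\cdot\Gamma}{\mult_z\Gamma},
$$
where $\Gamma\subset X_k$ runs over the integral curves through $z$. It does not depend on $z$. If $E$ is the exceptional divisor on the blowing-up of $z\in X_k$, then $\eps(L,x)$ is the largest $t$ for which $L-tE$ is nef. It is positive, and $L-tE$ is ample for $0<t<\eps(L,x)$. None of this requires $X_k$ to be smooth or reduced.

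A \emph{test curve} is a non-constant $k$-morphism $g:C\ra X_k$ from a smooth connected projective curve. The \emph{center} of a test curve, or of an integral curve in $X_k$, is the image in $X$ of its generic point.

\begin{lemma}
\label{surface}
Let $S$ be an ample prime divisor on a Calabi--Yau threefold, with generic point $\xi$. Then $\eps(S,\xi)\geq 1/2$.
\end{lemma}

\proof
Let $z$ lie over $\xi$, and let $\Gamma$ be a curve through $z$. Put $m=\mult_z\Gamma$ and $\delta=S\cdot\Gamma\geq 1$. If $\Gamma\not\subset S_k$ then $m\leq\delta$.

Suppose $\Gamma\subset S_k$. Take the reduced component of $S\otimes F^\alg$ over which $z$ lies, and let $T$ be the minimal resolution of its normalization. The pull-back $A$ of $\O_X(S)$ is nef, with $A^2\geq 1$. We have $\omega_S\equiv\O_S(S)$. The conductor formula, Theorem \ref{base change} and the minimality of $T$ show that $A-K_T$ is numerically equivalent to an effective $\QQ$-divisor on $T$. The strict transform $\Gamma'\subset T_k$ is not contained in its support, because $z$ lies over the generic point of $T$. Adjunction and the Hodge Index Theorem give
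$$
m(m-1)-2\leq(\Gamma')^2+K_T\cdot\Gamma'\leq\delta^2+\delta.
$$
Thus $m\leq\delta+1\leq 2\delta$.
\qed

\section{Statement of the main results}
\label{Statement}

In this section the ground field is an arbitrary field of characteristic $p>0$.

\begin{theorem}
\label{main smooth}
There is a constant $p_0$ such that every simple Calabi--Yau threefold in characteristic $p>p_0$ is smooth.
\end{theorem}

\begin{theorem}
\label{main hodge}
There is a constant $N_0$ such that $\sum_{i,j}h^j(\Omega^i_{X/F})\leq N_0$ for every smooth simple Calabi--Yau threefold $X$ in positive characteristic.
\end{theorem}

In particular, $N_0$ also bounds the dimension of de Rham cohomology and the Betti numbers. Applying Theorem \ref{main smooth} to generic fibers gives:

\begin{corollary}
Let $f:Z\ra B$ be a projective morphism of relative dimension three between smooth varieties in characteristic $p>p_0$, with $f_*\O_Z=\O_B$. Suppose the generic fiber has $c_1=0$ and Picard number one. Then $f$ is smooth over a dense open subset of $B$.
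\end{corollary}

The exceptional primes go well beyond those for curves:

\begin{proposition}
Over $F=\FF_{41}(a_0,\ldots,a_4)$, the quintic $X\subset\PP^4$ with equation $\sum_{i\in\ZZ/5}a_ix_i^4x_{i+1}=0$ is a Calabi--Yau threefold of Picard number one that is not smooth.
\end{proposition}

\proof
As the generic member of a linear system, $X$ is regular outside the base locus. At a base point there is an index with $x_{i-1}\neq 0$ and $x_i=0$. There the derivative with respect to $x_i$ is $a_{i-1}x_{i-1}^4\neq 0$. So $X$ is regular, and its Picard number is one by the Grothendieck--Lefschetz Theorem.

Write $m_i=a_ix_i^4x_{i+1}$, and note that $10^5=1$ in $\FF_{41}$. The equations $m_i=10^i$ have a solution over $F^\alg$, since the exponent matrix has non-zero determinant over $\ZZ$. At this point $\sum m_i$ vanishes, and so do the logarithmic derivatives $4m_i+m_{i-1}$.
\qed

\medskip
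The two theorems are proved in Section \ref{Proofs}.

\section{Frobenius direct images}
\label{Frobenius}

Let $X$ be a Calabi--Yau threefold. A \emph{fractional divisor} is a divisor with coefficients in $\ZZ[1/p]$. Given such an $L$, take $q=p^e$ so large that $qL$ is integral, and put
$$
\shV_e(L)=\Phi^e_*\O_X(qL).
$$
Since $X$ is regular, this is locally free, of rank $r=q^{d+3}$. We have
\begin{equation}
\label{slope}
c_1(\shV_e(L))\equiv rL.
\end{equation}
Indeed, $c_1(\shV_e(L))-c_1(\shV_e(0))$ is the norm of $qL$, which is numerically $rL$. The duality $\shV_e(0)^\vee\simeq\Phi^e_*(\omega_X^{1-q})$ then gives $c_1(\shV_e(0))\equiv 0$.

A section of $\O_X(qL')$ defines a linear map $\shV_e(L)\ra\shV_e(L+L')$. For an ideal $\mathfrak a$, the subsheaf $\mathfrak a\shV_e(L)$ is the direct image of $\mathfrak a^{[q]}\O_X(qL)$.

We say that a vector bundle $\shV$ \emph{generates $N$-jets} at $x$ if $H^0(\shV_k)\ra\shV_k/\maxid_z^{N+1}\shV_k$ is surjective, where $z$ lies over $x$. Equivalently, the jets of global sections generate the sheaf of principal parts $\shP^N_{X/F}(\shV)$ at $x$. This is an open condition.

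\begin{lemma}
\label{jets}
Let $L$ be an ample fractional divisor with $\eps(L,x)>N+3$. Then $\shV_e(L)$ generates $N$-jets at $x$ for all $e\gg 0$. If $x$ is a smooth point, this holds on a neighborhood of $x$ that is independent of $e$.
\end{lemma}

\proof
View the source of $\Phi^e$ as a scheme over $F^{1/q}$. Then $H^0(\shV_k)\ra\shV_k/\maxid_z^{N+1}\shV_k$ is linear over the local Artin ring $F^{1/q}\otimes_Fk$. Modulo the maximal ideal it becomes, up to a Frobenius twist of scalars, the map
\begin{equation}
\label{frobenius jets}
H^0(X_k,\O(qL))\longrightarrow\O(qL)/(\maxid_z^{N+1})^{[q]}\O(qL).
\end{equation}
By the Nakayama Lemma it suffices to show that \eqref{frobenius jets} is surjective.

Choose $t\in\ZZ[1/p]$ with $N+3<t<\eps(L,x)$. Serre vanishing on the blowing-up of $z$ shows that $\O_X(qL)$ generates $tq$-jets at $x$, for some $q=q_0$. This remains true on a neighborhood. Taking products of sections, we get it there for all $q\geq q_0$.

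The ideal $\maxid_z$ has a reduction $\mathfrak b$ with three generators. So there is a constant $c$ with
$$
\maxid_z^{(N+3)q+c}\subset\mathfrak b^{(N+3)q}\subset(\mathfrak b^{N+1})^{[q]}\subset(\maxid_z^{N+1})^{[q]}
$$
for all $q$. At smooth points one may take $c=0$. Both assertions follow.
\qed

\medskip
We will repeatedly use that on a curve, a vector bundle that is generically generated by global sections has non-negative degree.

\begin{lemma}
\label{quotients}
Suppose $\shV=\shV_e(L)$ generates $1$-jets at the center of a test curve $g:C\ra X_k$. Then every locally free quotient $\shQ$ of $g^*\Omega^1_{X/F}$ satisfies $\deg\shQ\geq-(\rank\shQ+1)(L\cdot C)$.
\end{lemma}

\proof
The sequence $0\ra\Omega^1_{X/F}\otimes\shV\ra\shP^1_{X/F}(\shV)\ra\shV\ra 0$ stays exact on $C$. Its push-out is an extension of $g^*\shV$ by $\shQ\otimes g^*\shV$ that is generically generated by global sections. Computing its degree with \eqref{slope} gives the claim.
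\qed

\begin{lemma}
\label{key}
Let $\Gamma\subset X_k$ be an integral curve and $z\in\Gamma(k)$. Suppose $\shV=\shV_e(L)$ is globally generated at the center of $\Gamma$. Suppose further that $H^0(\maxid_z^N\shV_k)$ spans a subspace of dimension at least $r/2$ at the generic point of $\Gamma$. Then $N\mult_z\Gamma\leq 2(L\cdot\Gamma)$.
\end{lemma}

\proof
Let $g:C\ra\Gamma$ be the normalization. The divisor $g^{-1}(z)$ has degree $\mult_z\Gamma$. The given sections vanish to order $N$ along it. Hence the subbundle $\shV'\subset g^*\shV$ that they generically span has degree at least $(r/2)N\mult_z\Gamma$. The quotient $g^*\shV/\shV'$ has non-negative degree, so $\deg\shV'\leq r(L\cdot\Gamma)$.
\qed

\medskip
This has two consequences. The first is our substitute for differentiation. We stress that $\mult_xD$ denotes the order of vanishing in the regular local ring $\O_{X,x}$, and not a multiplicity on $X_k$.

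\begin{proposition}
\label{propagation}
Let $H$ be an ample divisor, $D\sim_\QQ H$ an effective $\QQ$-divisor, and $\eps>0$. Let $\Gamma\subset X_k$ be an integral curve with center $x'$, and let $z\in\Gamma(k)$ lie over $x$. Suppose
$$
\eps(H,x')\geq\eps,\qquad H\cdot\Gamma\leq 2\eps\mult_z\Gamma,\qquad\mult_xD\geq 100\eps.
$$
Then $\mult_{x'}D\geq\frac1{42}\mult_xD$.
\end{proposition}

\proof
Put $m=\mult_xD$ and suppose $\mult_{x'}D<m/42$. Let $s\in H^0(\O_X(jH))$ be a section with divisor $jD$, and set $n=\lceil 21q/jm\rceil$. Choose $\lambda\in\ZZ[1/p]$ with $3<\lambda\eps\leq 4$, and put $\lambda'=\lambda+nj/q$. For large $q$ we have $\lambda'\eps\leq 17/4$, and $s^n$ has order $\nu<q/2$ at $x'$. Consider the map
$$
s^n:\shV_e(\lambda H)\longrightarrow\shV'=\shV_e(\lambda'H).
$$
For large $q$ the source is globally generated at $x'$, by Lemma \ref{jets}. So is the target, because $\O_X(njH)$ is globally generated.

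The ideal $\maxid_x$ has at most three generators, so $s^n\in\maxid_x^{21q}\subset(\maxid_x^{18})^{[q]}$. Thus at $x$ the image of our map lies in $\maxid_x^{18}\shV'$.

Next we estimate its rank at $x'$. Let $R=\O_{X,x'}$, of dimension $\delta$. Passing to the associated graded ring and then to an initial monomial of $s^n$, we see that $R/(\maxid_R^{[q]},s^n)$ has length at most $\nu q^{\delta-1}$. This is less than half the length of $R/\maxid_R^{[q]}$. So the map has rank at least $r/2$ at $x'$.

Lemma \ref{key} now applies to $\shV'$ and gives $18\mult_z\Gamma\leq 2\lambda'(H\cdot\Gamma)\leq 17\mult_z\Gamma$, a contradiction.
\qed

\medskip
The second consequence says that a small Seshadri constant costs a definite proportion of jets.

\begin{proposition}
\label{gap}
Let $L$ be an ample fractional divisor with $\eps(L,x)<6$, and let $z$ lie over $x$. For $e\gg 0$ and $\shV=\shV_e(L)$, the cokernel of $H^0(\shV_k)\ra\shV_k/\maxid_z^{13}\shV_k$ has dimension greater than $r/2$.
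\end{proposition}

\proof
Choose a fractional divisor $L'=tL$ with $t>1$ and $3<\eps(L',x)<6$. Choose a curve $\Gamma$ through $z$ with $L'\cdot\Gamma<6\mult_z\Gamma$. For large $e$ the bundle $\shV_e(L')$ is globally generated at $x$, and some section of $\O_X(qL'-qL)$ does not vanish at $x$. The latter gives a map $\shV\ra\shV_e(L')$ that is bijective near $x$.

Suppose the cokernel has dimension at most $r/2$. Then $H^0(\maxid_z^{12}\shV_k)$ maps onto a subspace of codimension at most $r/2$ in $\maxid_z^{12}\shV_k/\maxid_z^{13}\shV_k$. Let $g:C\ra\Gamma$ be the normalization, let $c$ be a point over $z$, and write $\maxid_z\O_{C,c}=\maxid_c^\nu$. The space $\maxid_z^{12}\shV_k/\maxid_z^{13}\shV_k$ surjects onto the fiber of $g^*\shV(-12\nu c)$ at $c$. So our sections span a subspace of dimension at least $r/2$ in this fiber, and hence also at the generic point of $C$.

Now map them to $\shV_e(L')$. Lemma \ref{key} gives $12\mult_z\Gamma\leq 2(L'\cdot\Gamma)$, a contradiction.
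\qed

\section{The Seshadri constant at the generic point}
\label{Generic}

Let $X$ be a simple Calabi--Yau threefold and $H$ an ample divisor. Let $\mu$ be the length of the local Artin ring $F(X)\otimes F^\alg$, and put $w=(H^3/\mu)^{1/3}$. Thus $w^3$ is the degree of $(X_k)_\red$.

\begin{theorem}
\label{generic}
We have $\eps(H,\eta)\geq 10^{-4}w$.
\end{theorem}

\proof
Put $\eps=\eps(H,\eta)$ and suppose $\eps<10^{-4}w$.

\emph{Step 1: A very singular divisor.}
Choose $t_1,t_2,t_3\in F(X)$ that give a separating transcendence basis for the function field of $(X\otimes F^\alg)_\red$. Let $F'$ be the separable closure of $F(t_1,t_2,t_3)$ in $F(X)$. That function field is both separable and purely inseparable over the field $F'\otimes F^\alg$, so the two coincide. Therefore $[F(X):F']=\mu$.

By Lemma \ref{field change}, the scheme $X'=X\otimes F'$ is a simple Calabi--Yau threefold. It has a closed point $y_0$ of degree $\mu$ lying over $\eta$. Compare $h^0(\O_{X'}(nH))\sim n^3H^3/6$ with $\dim_{F'}\O_{X'}/\maxid_{y_0}^j=\mu\binom{j+2}3$. This yields an effective $D\sim_\QQ H$ on $X'$ with $\mult_{y_0}D\geq w/2$.

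Fix an embedding $F'\subset k$, so that $X'_k=X_k$. Call an integral curve $\Gamma\subset X_k$ \emph{short at $z$} if its center in $X$ is $\eta$ and $H\cdot\Gamma\leq 2\eps\mult_z\Gamma$. Such curves exist for each $z$ over $\eta$. Suppose $\Gamma$ is short at a point over $y\in X'$, and has center $y'$ in $X'$. Since $w/84\geq 100\eps$, Proposition \ref{propagation} on $X'$ gives
\begin{equation}
\label{step}
\mult_yD\geq w/84\quad\Longrightarrow\quad\mult_{y'}D\geq\tfrac1{42}\mult_yD.
\end{equation}

\emph{Step 2: It suffices to find $y_2\in X'$ over $\eta$, of codimension at most one, with $\mult_{y_2}D\geq w/3528$.}
Indeed, the closure of such a point is a prime divisor $S$. Since $X'$ is simple, $S$ is ample and $H-(w/3528)S$ is nef. Lemma \ref{surface} gives $\eps=\eps(H,y_2)\geq w/7056$, a contradiction.

\emph{Step 3: The first curve.}
Applying \eqref{step} at $y_0$, we get a non-closed point $y_1\in X'$ over $\eta$ with $\mult_{y_1}D\geq w/84$. We are done unless its closure $Z$ is a curve. Let $z$ lie over $y_1$. If some curve that is short at $z$ is not contained in $Z_k$, then its center in $X'$ serves as $y_2$.

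So assume that all of them lie in $Z_k$. Only one component of $Z_k$ passes through $z$, and its reduction $\Gamma$ is smooth at $z$. Hence $\Gamma$ is the only curve that is short at $z$, and $H\cdot\Gamma\leq 2\eps$. In particular $\Gamma$ is short at each of its points.

\emph{Step 4: A base point.}
The point $z$ gives an embedding $F(X)\subset k$. By uniqueness, every automorphism of $k$ over this subfield stabilizes $\Gamma$. So the field of definition of $\Gamma$ over $F$ lies in the perfect closure of $F(X)$. It also lies in the algebraic closure $F''\subset k$ of $F'$. It is not algebraic over $F$, because $\Gamma$ has center $\eta$.

Thus there is a non-constant $\varphi\in F(X)$ with $\varphi(z)\in F''$. Since $z$ is a generic point of $\Gamma$ over $F''$, the function $\varphi$ is constant on $\Gamma$, with a value other than $0$ and $\infty$. The zero divisor of $\varphi$ is ample, so it meets $\Gamma$ in some point $b\in X(F'')$. Its image $x\in X$ must be a point of indeterminacy for $\varphi$. Therefore $\trdeg_F\kappa(x)\leq 1$.

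\emph{Step 5: The second curve.}
Regard $\kappa(x)$ as a subfield of $F''$ via $b$. Choose an automorphism $\sigma$ of $k$ over $\kappa(x)$ such that $\sigma(F'')$ and $F''$ are algebraically independent over $\kappa(x)$. The curve $\sigma(\Gamma)$ is short at $b$. Let $y_2$ be its center in $X'$. The point $b$ lies over a point of $Z$, where the multiplicity of $D$ is at least $w/84$ by semicontinuity. So \eqref{step} gives $\mult_{y_2}D\geq w/3528$.

The function field of $\sigma(\Gamma)$ over $\sigma(F'')$ contains $\kappa(x)$ and a copy $M$ of $F(X)$. It is algebraically independent from $F''$ over $\kappa(x)$. Since $\kappa(y_2)=MF'$, we get
$$
\trdeg_{F'}\kappa(y_2)=\trdeg_{F''}MF''=\trdeg_{\kappa(x)}M\kappa(x)\geq 3-1.
$$
So $y_2$ has codimension at most one, as required.
\qed

\section{Points of codimension one}
\label{Codimension}

We keep the setting of the previous section.

\begin{proposition}
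\label{normal}
If $p>10^{16}$, then $X$ is smooth at all points of codimension at most one.
\end{proposition}

\proof
Let $Y$ be the normalization of $(X\otimes F^\alg)_\red$. Choose a fractional multiple $L$ of $H$ with $4<\eps(L,\eta)\leq 5$, and let $v$ be its degree on $Y$. Theorem \ref{generic} gives $v\leq(5\cdot 10^4)^3$. Some $\shV_e(L)$ generates $1$-jets on a dense open set. So Lemma \ref{quotients} applies to a general complete intersection curve $C\subset Y_k$ for a large multiple of $L$. This curve lies in the smooth locus of $Y_k$. Write $g:C\ra X_k$ for the resulting test curve.

Suppose $X$ is geometrically non-reduced. The image of $g^*\Omega^1_{X/F}$ in $\Omega^1_{Y_k/k}|C$ has rank three and degree at most $K_Y\cdot C$. Hence $-K_Y\cdot L^2\leq 4v$. With $M$ as in Theorem \ref{base change}, this gives $(p-1)(M\cdot L^2)\leq 4v$. Some member of $|M|$ on $Y_k$ passes through a given point over $\eta$. Intersecting its strict transform with $(L-4E)^2$ gives $M\cdot L^2\geq 16$. So $p-1\leq v/4$, a contradiction.

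Thus $X$ is geometrically reduced, and $v=L^3$. Suppose the locus of non-smoothness contains a prime divisor $S$. The map $\Omega_F\otimes\O_C\ra g^*\Omega_X$ is injective, and its maximal minors vanish along $g^*S$. So the saturation of its image has degree at least $S\cdot C$. The quotient has rank three, and Lemma \ref{quotients} gives $S\cdot L^2\leq 4v$. By the Khovanskii--Teissier inequality,
$$
0<S^3\leq(S\cdot L^2)^3/v^2\leq 64v<10^{16}.
$$
But $S^3$ is the degree of a zero-cycle on $S$, so it is divisible by $p$ by Lemma \ref{corank}. This is a contradiction.
\qed

\begin{theorem}
\label{codimension one}
Suppose $X$ is smooth at all points of codimension at most one. Then $\eps(H,x)\geq 10^{-9}(H^3)^{1/3}$ for each such point $x$.
\end{theorem}

\proof
Choose a fractional multiple $L$ of $H$ with $15<\eps(L,\eta)\leq 16$. Then $(L^3)^{1/3}\leq 16\cdot 10^4$. It suffices to show $\eps(L,\xi)\geq 1/1820$ for the generic point $\xi$ of each prime divisor $S$. We may assume $\eps(L,\xi)<6$.

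Let $\shV=\shV_e(L)$ with $e$ large. On the smooth locus, $\shP^{12}_{X/F}(\shV)$ is locally free of rank $\binom{15}3r=455r$. Its determinant extends to an invertible sheaf on $X$ of numerical class $455rL$. Jets of global sections generate this bundle at $\eta$, by Lemma \ref{jets}. At $\xi$ they span a subspace of codimension greater than $r/2$, by Proposition \ref{gap}. So suitable $455r$ of them give a non-zero section of the determinant that vanishes to order greater than $r/2$ along $S$.

Hence $910L-S$ is numerically equivalent to an effective $\QQ$-divisor, and is thus nef. Lemma \ref{surface} yields $910\,\eps(L,\xi)\geq 1/2$.
\qed

\section{Bounds on cohomology}
\label{Cohomology}

In this section $X$ is a Calabi--Yau threefold, \emph{not necessarily simple}. We fix an ample fractional divisor $L$, put $v=L^3$, and assume:
\begin{equation}
\label{hypothesis}
\text{each $x\in X$ of codimension $\leq 1$ is smooth and has $\eps(L,x)>4$.}
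\end{equation}
Note that $v>64$. Let $U\subset\Omega_F$ be a vector subspace such that $U\otimes\O_X\ra\Omega_X$ is the inclusion of a subbundle. Let $\shE$ be the quotient and $\rho\geq 3$ its rank. Then $c_1(\shE)\equiv 0$. We write $a\lesssim b$ if $a\leq(\rho v)^cb$ for some absolute constant $c$.

\begin{theorem}
\label{cohomology}
For $\shG=\Lambda^m\shE^\vee\otimes\Lambda^n\shE$ with $0\leq m,n\leq 3$, we have $h^i(\shG)\lesssim 1$ for all $i$.
\end{theorem}

The proof occupies the rest of the section. By Lemma \ref{jets} and quasicompactness, there is a closed set $\Sigma\subset X$ of dimension at most one such that $X\smallsetminus\Sigma$ is smooth and $\shV_e(L)$ generates $1$-jets there for all $e\gg 0$. Call a test curve \emph{admissible} if its center is not in $\Sigma$.

\begin{lemma}
\label{flags}
Every admissible test curve has a finite cover $C$ on which $\shE$ acquires a filtration with invertible quotients whose degrees $d_i$ satisfy $\sum|d_i|\leq 9(L\cdot C)$. The same holds for $\Omega_X$.
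\end{lemma}

\proof
The second statement is the case $U=0$ of the first. Let $g:C\ra X_k$ be admissible, and let $\shQ$ be a quotient bundle of $g^*\shE$. The saturated image of $\Omega_F\otimes\O_C$ in $\shQ$ has non-negative degree. Its cokernel is a quotient of $g^*\Omega^1_{X/F}$, of rank at most three. By Lemma \ref{quotients} we have $\deg\shQ\geq-4(L\cdot C)$. So all subbundles of $g^*\shE$ have degree at most $4(L\cdot C)$.

Build a filtration by successively choosing line subbundles of maximal degree. If $\gamma$ is the genus of $C$, Riemann--Roch on the subquotients of rank two gives $d_{i+1}\leq d_i+2\gamma$. Let $j$ be the last index with $d_j>0$, if there is one. Then $d_i\geq-2\gamma\rho$ for $i\leq j$. So the sum of the positive $d_i$ is at most $d_1+\ldots+d_j+2\gamma\rho^2$. Since $\sum d_i=0$, we get $\sum|d_i|\leq 8(L\cdot C)+4\gamma\rho^2$.

Now apply this to a high Frobenius cover of $C$, which has the same genus and arbitrarily large $L$-degree.
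\qed

\medskip
Say that a vector bundle has \emph{width at most $t$} if every admissible test curve has a finite cover $C$ on which the bundle acquires a filtration with invertible quotients whose degrees have absolute value at most $t(L\cdot C)$. Width is subadditive in tensor products, and $\shE$ has width at most $9$. Moreover, consider a representation of $\mathrm{GL}_\rho$ whose weights $(\nu_i)$ all satisfy $\sum|\nu_i|\leq a$. The bundle it associates to $\shE$ has width at most $9a$.

\begin{lemma}
\label{width}
Let $\shF$ be a vector bundle of width at most $t$. Then:
\begin{enumerate}
\item The bundle $\Phi^e_*\shF$ has width at most $t/q+9$.
\item We have $h^0(\shF)\leq(tv+1)^3\rank\shF$.
\end{enumerate}
\end{lemma}

\proof
(i) The powers of the diagonal ideal define a filtration on $\Phi^{e*}\Phi^e_*\shF$, compare \cite{Sun}. The associated graded sheaf is $\shF$ tensored with the symmetric algebra of $\Omega_X$ modulo $q$-th powers of linear forms. On a suitable cover $C$, Lemma \ref{flags} refines this by monomials with exponents less than $q$. The resulting invertible quotients have degrees of absolute value at most $(t+9q)(L\cdot C)$. This is a filtration for the pull-back of $\Phi^e_*\shF$ to the $e$-th Frobenius cover of $C$, whose $L$-degree is $q(L\cdot C)$.

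(ii) Blow up a point $z\in X_k$ lying over $\eta$. A non-zero section that vanishes to order $j$ at $z$ gives a section of $\shF(-jE)$. Restrict it to a general complete intersection curve for a multiple of the ample divisor $L-E$. This gives
$$
j=jE\cdot(L-E)^2\leq tL\cdot(L-E)^2=tv.
$$
So sections are determined by their $\lfloor tv\rfloor$-jets at the smooth point $z$.
\qed

\medskip
Let $\pi:P\ra X$ be the bundle of complete flags in $\shE$. Let $D_j$ be the determinant of the tautological quotient $\shQ_j$ of rank $j$. Sums over $j$ run over $1\leq j\leq\rho-1$. Fix an effective divisor $T\subset X$ whose class is a positive multiple of $L$ and which meets $\Sigma$ in a finite set.

\begin{lemma}
\label{positivity}
Let $A\equiv\sum a_jD_j+bL$ be a fractional divisor on $P$, with integers $1\leq a_j\leq 5$ and $b\geq 6\rho^2-1$. For $q\gg 0$ we have $H^2(P,\O_P(qA))=0$, and $\pi_*\O_P(qA)$ is globally generated outside $\Sigma$. Furthermore, $|c_2(\shE)\cdot L|\leq 4\rho^2v$.
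\end{lemma}

\proof
Let $\shV=\shV_e(L)$ with $e$ large. Outside $\Sigma$, the jets $J(s)$ of global sections generate the absolute principal parts $\shP^1_{X/\FF_p}(\shV)$. Indeed, they generate the relative ones, and the kernel is generated by $J(as)-aJ(s)=da\otimes s$ for $a\in F$. Push out along $\pi^*\Omega_X\ra\shQ_j$ and take determinants. We see that $D_j+(j+1)L$ is numerically equivalent to a fractional divisor $B_j$ for which $rB_j$ is base-point-free outside $\pi^{-1}(\Sigma)$.

Each $B_j$ is nef on $P_T=\pi^{-1}(T)$, because the curves there that lie over $\Sigma$ are contained in fibers of $\pi$. Since $b>\sum a_j(j+1)$ and $\sum D_j$ is $\pi$-ample, the divisor $A-\sum(a_j-\delta)B_j$ is ample for small $\delta>0$ in $\ZZ[1/p]$.

It follows that for some $p$-power $q_0$, the sections of $q_0A$ embed $\pi^{-1}(X\smallsetminus\Sigma)$ as a closed subscheme in a projective space over $X\smallsetminus\Sigma$. Relative Serre vanishing gives the statement on global generation.

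It also follows that $A$ is ample on $P_T$. By Fujita vanishing (\cite{Lazarsfeld}, Theorem 1.4.35 and Remark 1.4.36), for large $q$ we have $H^1(P_T,\O(qA+lT))=0$ for all $l\geq 0$. So $H^2(P,\O(qA))$ injects into $H^2(P,\O(qA+lT))$. For large $q$ the higher direct images of $\O_P(qA)$ vanish, so the latter group is zero for $l\gg 0$.

Finally, $\xi=c_1(\O(1))+2L$ is nef on the bundle of rank-one quotients of $\shE|T$, because its pull-back to $P_T$ is $B_1$. The Khovanskii--Teissier inequality on each component gives $0\leq\xi^{\rho+1}\leq 4\rho^2(L^2\cdot T)$. On the other hand, $\xi^{\rho+1}=(2\rho(\rho+1)L^2-c_2(\shE))\cdot T$. The last assertion follows.
\qed

\medskip
Now set $A=3\sum D_j+6\rho^2L$, take $q=p^e$ large, and define
$$
\shS=\pi_*\O_P(qA)\qquad\text{and}\qquad\shV=\Phi^e_*\shS.
$$
For the rest of the section, $r=q^{d+3}\rank\shS$ denotes the rank of this new bundle $\shV$.

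\begin{lemma}
\label{auxiliary}
The bundle $\shV$ is globally generated outside $\Sigma$. For $\shG$ as in Theorem \ref{cohomology} we have
$$
|\ch_3(\shG)|\lesssim 1,\qquad h^1(\shG\otimes\shV)\lesssim r,\qquad h^0(\shG\otimes\shV\otimes\shV)\lesssim r^2.
$$
\end{lemma}

\proof
By Lemma \ref{positivity}, the sheaf $\shS(-qL)$ is globally generated outside $\Sigma$. So there $\shV$ is a quotient of a sum of copies of $\shV_e(L)$, via a globally defined map. This gives the first statement.

Write $\shS=\shS_0(6\rho^2qL)$. The bundle $\shS_0$ is associated to $\shE$ by the dual Weyl module with highest weight $3q(\rho-1,\ldots,1,0)$. Hence $\shS$ has width $\lesssim q$. By Lemma \ref{width}, the bundle $\shV$ has width $\lesssim 1$, and
$$
h^0(\shG\otimes\shV)\lesssim r,\qquad h^0(\shG\otimes\shV\otimes\shV)\lesssim r^2.
$$

We have $\shG\otimes\shV=\Phi^e_*(\Phi^{e*}\shG\otimes\shS)$. The weights of $\shG$ have entries in $\{-1,0,1\}$, and $D_\rho\equiv 0$. So $\pi^*\shG$ has a filtration with invertible quotients of numerical class $\sum n_jD_j$, where $|n_j|\leq 2$. Lemma \ref{positivity} applies to the sum of $A$ with each of these classes. Since the higher direct images of $\O_P(qA)$ vanish, we obtain
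$$
H^2(X,\shG\otimes\shV)=0.
$$

Now apply Riemann--Roch for local complete intersections (\cite{Fulton}, Section 18.3). We may discard all terms divisible by $c_1(\shE)$. The Todd class is then $1+c_2(\shE)/12$. The multiset of weights of $\shS_0$ is symmetric under $\nu\mapsto-\nu$ modulo $(1,\ldots,1)$, so $\ch_3(\shS_0)=0$. The classes $\ch_2(\shG)$ and $\ch_2(\shS_0)/(q^2\rank\shS_0)$ are multiples of $c_2(\shE)$, with coefficients of absolute value $\lesssim 1$. Using the bound on $c_2(\shE)\cdot L$ and the equality $\chi(\shG\otimes\shV)=q^d\chi(\Phi^{e*}\shG\otimes\shS)$, we get
\begin{equation}
\label{euler}
|\chi(\shG\otimes\shV)-r\ch_3(\shG)|\lesssim r.
\end{equation}

Since $H^2$ vanishes, $\chi(\shG\otimes\shV)\leq h^0(\shG\otimes\shV)\lesssim r$. Thus $\ch_3(\shG)\lesssim 1$. The same applies to $\shG^\vee$, and $\ch_3(\shG^\vee)=-\ch_3(\shG)$. So $|\ch_3(\shG)|\lesssim 1$. Finally, $h^1(\shG\otimes\shV)\leq h^0(\shG\otimes\shV)-\chi(\shG\otimes\shV)\lesssim r$ by \eqref{euler}.
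\qed

\medskip
\emph{Proof of Theorem \ref{cohomology}.}
Choose $r$ global sections of $\shV$ that form a basis at $\eta$. They give an exact sequence
$$
0\longrightarrow\O_X^{\oplus r}\longrightarrow\shV\longrightarrow\shN\longrightarrow 0.
$$
The torsion sheaf $\shN$ has projective dimension at most one, so its associated points have codimension one. They lie outside $\Sigma$, and $F$ is infinite. Hence there is a second map $\O_X^{\oplus r}\ra\shV$ that is bijective at all of them. The induced map $(\shG\otimes\shN)^{\oplus r}\ra\shG\otimes\shN\otimes\shV$ is injective.

Tensoring the exact sequence with $\shG$ and with $\shG\otimes\shV$, we obtain
\begin{gather*}
r\,h^1(\shG)\leq h^0(\shG\otimes\shN)+h^1(\shG\otimes\shV),\\
r\,h^0(\shG\otimes\shN)\leq h^0(\shG\otimes\shN\otimes\shV)\leq h^0(\shG\otimes\shV\otimes\shV)+r\,h^1(\shG\otimes\shV).
\end{gather*}
Together with Lemma \ref{auxiliary} this gives
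$$
h^1(\shG)\leq\frac{h^0(\shG\otimes\shV\otimes\shV)}{r^2}+\frac{2h^1(\shG\otimes\shV)}r\lesssim 1.
$$
Lemma \ref{width} bounds $h^0(\shG)$ and $h^3(\shG)=h^0(\shG^\vee\otimes\omega_X)$. Since $\chi(\shG)=\ch_3(\shG)$, the bound for $h^2(\shG)$ follows.
\qed

\section{Proofs of the main results}
\label{Proofs}

It remains to detect non-smoothness in cohomology. Simplicity is not needed for this.

\begin{theorem}
\label{criterion}
There is an absolute constant $c$ with the following property. If $X$ is a Calabi--Yau threefold that is not smooth, and $L$ satisfies \eqref{hypothesis}, then $p\leq(L^3)^c$.
\end{theorem}

\proof
We may assume $p\geq 5$. Choose $U\subset\Omega_F$ maximal such that $U\otimes\O_X\ra\Omega_X$ is the inclusion of a subbundle, and let $\shE$ be the quotient. Put $U'=\Omega_F/U$ and $l=\dim U'$. Then $l\geq 1$ because $X$ is not smooth, and $\rho=l+3$. The kernel of $U'\otimes\kappa(x)\ra\shE\otimes\kappa(x)$ has dimension equal to the corank of $x$.

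By maximality, every non-zero $u\in U'$ vanishes somewhere as a section of $\shE$. The points of positive corank form a set of dimension at most one. So the pairs $(x,u)$, where $u\neq 0$ vanishes at $x$ and $x$ has corank at most $l-2$, form a set of dimension at most $l-1$. Hence for general $u\in U'$, the zero scheme $Z$ is non-empty of dimension at most one, and all its points have corank at least
$$
n=\max(1,l-1).
$$
Note that $\rho\leq n+4$. By Lemma \ref{corank}, every closed point of $Z$ has inseparable degree divisible by $p^n$.

The homology sheaves of the Koszul complex of $u$ are supported on $Z$, so they have no cohomology in degrees $\geq 2$. For $\shF=\O_X$ or $\shF=\shE$, the two hypercohomology spectral sequences and Theorem \ref{cohomology} therefore give
\begin{equation}
\label{koszul}
h^i(\shF|Z)\leq\sum_{j=0}^3h^{i+j}(\Lambda^j\shE^\vee\otimes\shF)\lesssim 1.
\end{equation}
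We claim that one of $h^0(\O_Z)$, $h^1(\O_Z)$ and $h^1(\shE|Z)$ is at least $p^n/2$. This is clear if $Z$ is finite. Otherwise let $B$ be the normalization of a one-dimensional reduced component. Put $F'=H^0(B,\O_B)$, and let $\gamma$ be the genus of $B$ over $F'$.

Suppose $\gamma\geq 2$. The degree $(2\gamma-2)[F':F]$ of $\omega_B$ is positive and divisible by $p^n$. Hence $h^1(\O_Z)\geq h^1(\O_B)=\gamma[F':F]\geq p^n/2$.

Suppose $\gamma\leq 1$. Then $B$ is smooth over $F'$. For $\gamma=0$ it is a regular conic in odd characteristic. For $\gamma=1$ we use that regular genus-one curves in characteristic $p\geq 5$ are geometrically regular (\cite{Schroeer}, Theorem 2.3). So $B$ has a closed point that is separable over $F'$, and thus $[F':F]\geq p^n$. The pull-back of differentials gives a map from $\shE|Z$ to the direct image of $\Omega^1_{B/F'}$, whose cokernel has finite support. Therefore $h^1(\shE|Z)\geq h^1(\Omega^1_{B/F'})=[F':F]\geq p^n$. This proves the claim.

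With \eqref{koszul} we get $p^n\leq((n+4)v)^{c'}$ for an absolute constant $c'$. Taking $n$-th roots gives $p\leq(5v)^{c'}\leq v^{2c'}$.
\qed

\medskip
\emph{Proof of Theorem \ref{main smooth}.}
By Lemma \ref{field change} we may assume that $F$ is infinite and finitely generated. Let $p>10^{16}$. Then $X$ is smooth in codimension one, by Proposition \ref{normal}. Choose an ample fractional divisor with $4\cdot 10^9<(L^3)^{1/3}\leq 5\cdot 10^9$. By Theorem \ref{codimension one} it satisfies \eqref{hypothesis}. If $X$ is not smooth, Theorem \ref{criterion} gives $p\leq(5\cdot 10^9)^{3c}$.
\qed

\medskip
\emph{Proof of Theorem \ref{main hodge}.}
We make the same reduction on $F$. Now $X$ is smooth, so Theorem \ref{codimension one} applies for every $p$, and the same choice of $L$ satisfies \eqref{hypothesis}. Take $U=\Omega_F$, so that $\shE=\Omega^1_{X/F}$ has rank three. Theorem \ref{cohomology} bounds the numbers $h^j(\Lambda^i\shE)$ by an absolute constant.
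\qed

\end{document}
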